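\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem*{Comments}{Comments}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\RH}{\mathrm{RH}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{Moduli Spaces of $q$-Difference Equations\\ and the Oka Property of the Complement of a Smooth Cubic}
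\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The complement of a smooth cubic curve in $\PP^2$ is identified with the monodromy space of a family of $q$-difference equations of rank two. The Riemann--Hilbert map is shown to be a biholomorphism from an explicit algebraic surface, which is a union of three Zariski open copies of $\{1+xy\neq0\}\subset\C^2$. It follows that the complement of every smooth plane cubic is an Oka manifold. This answers a question of Forstneri\v c and L\'arusson. The same is proved for the complement of any smooth anticanonical curve in any del Pezzo surface.

\medskip\noindent
\emph{2020 Mathematics Subject Classification:} 32Q56; 39A13; 14D20; 14J26
\end{abstract}

\section{Introduction and summary}

A complex manifold $X$ is an \emph{Oka manifold} if every holomorphic map to $X$ from a neighbourhood of a compact convex set $K\subset\C^n$ is a uniform limit on $K$ of holomorphic maps $\C^n\to X$. Holomorphic maps from Stein manifolds to such an $X$ satisfy the Oka principle, with approximation and interpolation; we refer to \cite{Gr,F}.

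Complements of plane curves are a basic test for this notion. For a line or a smooth conic the complement is homogeneous, hence Oka. For a smooth curve of degree at least four, every holomorphic map from $\C^2$ to the complement has identically vanishing Jacobian \cite{CG}, so the complement is not Oka. For a smooth cubic, Buzzard and Lu \cite{BL} constructed a holomorphic map from $\C^2$ to the complement which has rank two somewhere. Whether this complement is Oka was asked in \cite{FL}, and the question is taken up again in \cite{Ha,F23}. As far as we know, it has remained open. For line arrangements see \cite{Ha}, and for Kusakabe's results on singular cubics see the account in \cite{F23}.

We answer the question with a method from the theory of Painlev\'e equations. Van der Put and Top \cite{PT} describe the moduli space of connections for ${\rm P}_5$ by two normal forms on the bundle $O\oplus O(-1)$. They prove that the Riemann--Hilbert map is bijective, hence an analytic isomorphism, and deduce the Painlev\'e property. We carry out this scheme for $q$-difference equations and use the isomorphism in the opposite direction. The surface we want to understand is the monodromy space, and its Oka property is read off from the normal forms of the equations.

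\subsection{Description of $\cM(\gamma)$ and $\cR(\gamma)$}

Fix $q\in\C$ with $0<|q|<1$, and $\gamma\in\C$. The points of $\cM(\gamma)$ are the equivalence classes of equations
\[
Y(z)=B(z)Y(qz),\qquad \det B=\gamma z^2-z^3,
\]
where $B$ is a polynomial $2\times2$ matrix with prescribed behaviour at $0$ and $\infty$. Such an equation has an entire solution, unique up to a scalar. Near $\infty$ this solution is expressed by a theta function from a fixed space $\Theta$ of dimension three. This gives a point of $\PP(\Theta)\cong\PP^2$.

For $\gamma=0$, the points which do not occur form a smooth cubic $C_q\cong\C^*/q^\Z$, and $\cR(0)=\PP^2\setminus C_q$. For $\gamma\ne0$ there is one more datum, a line in $\C^2$. Then $\cR(\gamma)$ is the complement of the strict transform of $C_q$ in the blow-up of $\PP^2$ at a point of $C_q$. Put
\[
Z=\{(x,y)\in\C^2\mid 1+xy\neq0\}.
\]

The first main result (Proposition~\ref{charts} and Theorem~\ref{iso}): \emph{For all $q$ and $\gamma$, the Riemann--Hilbert map $\RH\colon\cM(\gamma)\to\cR(\gamma)$ is biholomorphic. The surface $\cM(\gamma)$ is covered by Zariski open subsets isomorphic to $Z$, three if $\gamma=0$ and four if $\gamma\neq0$.}

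The second main result (Theorem~\ref{oka}): \emph{The complement of a smooth cubic curve in $\PP^2$ is an Oka manifold. More generally, $X\setminus E$ is Oka for every del Pezzo surface $X$ and every smooth anticanonical curve $E\subset X$.}

\begin{Comments}\leavevmode
\begin{enumerate}
\item[(1)] The first result says more than the Oka property. For instance, the complement of a smooth cubic contains three disjoint closed copies of $\C$ whose complement is biholomorphic to $\C^*\times\C^*$ (Corollary~\ref{torus}).
\item[(2)] The map $\RH$ is transcendental, and the charts isomorphic to $Z$ have no algebraic counterpart in $\PP^2\setminus C_q$ (Remark~\ref{nonalg}).
\item[(3)] No genericity assumption is made on $q$ or $\gamma$. This matters for the application. We reach $\PP^1\times\PP^1$ through a double cover, which is a special del Pezzo surface of degree four.
\end{enumerate}
\end{Comments}

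The paper is arranged as follows. Section~\ref{S} defines the set $\mathbf S(\gamma)$ of equations and solves them at $0$ and $\infty$. Section~\ref{R} defines $\cR(\gamma)$ and proves that $\mathbf S(\gamma)\to\cR(\gamma)$ is a bijection. Section~\ref{M} gives $\mathbf S(\gamma)$ the structure of a surface $\cM(\gamma)$. Section~\ref{O} derives the Oka property.

\subsection*{Comparison with earlier work}

The Riemann--Hilbert correspondence for $q$-difference equations goes back to Birkhoff \cite{Bi}. The local theory at irregular points, and its relation with vector bundles on $\C^*/q^\Z$, is developed in \cite{PR,RSZ}. Kontsevich and Soibelman have described the global correspondence in terms of bundles on this curve with two filtrations. Proposition~\ref{bij} is an instance of that picture, for which we give a direct proof. The description of $\PP^2\setminus C_q$ by stable bundles of rank two is familiar from the Poisson structures of Feigin and Odesskii \cite{FO}. Surfaces such as $\cM(\gamma)$ appear in Sakai's theory \cite{Sa}.

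The closest work concerns $q$-Painlev\'e VI. Its monodromy space was studied by Ohyama, Ramis and Sauloy \cite{ORS}. Joshi and Roffelsen \cite{JR} showed, under conditions on the parameters, that it is an affine del Pezzo surface of degree four. So the appearance of affine del Pezzo surfaces as monodromy spaces is not our discovery. The contributions here are the explicit isomorphism in degrees nine and eight for all parameters, the covering by copies of $Z$, and the consequences in Oka theory. The last step uses Kusakabe's localization theorem \cite{Ku}.

\section{The set $\mathbf S(\gamma)$ of $q$-difference equations}\label{S}

For a function $F$ we write $F^\sigma(z)=F(qz)$. Put
\[
\delta=\gamma z^2-z^3,\qquad \Delta=\diag(1,z),\qquad J=\mat{0}{z^3}{1}{0},\qquad D(z)=\prod_{n\geq1}\Big(1-\frac{\gamma q^n}{z}\Big).
\]
Then $-z^3D^\sigma=\delta D$. If $\gamma=0$, then $D=1$. If $\gamma\ne0$, the zeros of $D$ are the points $z_n:=\gamma q^{n+1}$, $n\geq0$, and they are simple.

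Let $\cA(\gamma)$ be the set of polynomial matrices $B=\smat abcd$ with the following properties:
\begin{enumerate}
\item[(1)] $\det B=\delta$.
\item[(2)] $B(0)$ has trace $1$. Thus its eigenvalues are $1$ and $0$.
\item[(3)] The matrix
\[
\widetilde B:=\Delta B(\Delta^\sigma)^{-1}=\mat{a}{b/(qz)}{zc}{d/q}
\]
is $O(z^2)$ at $\infty$, and its coefficient $N$ of $z^2$ is nilpotent.
\end{enumerate}
We write $a=\sum a_iz^i$, and similarly for $b,c,d$. Since $\det\widetilde B=\delta/q$ has degree $3$, the equality $\det N=0$ is automatic. So, given (1), condition (3) means
\begin{equation}\label{deg}
\deg a,\ \deg d\leq2,\qquad \deg b\leq3,\qquad \deg c\leq1,\qquad d_2=-qa_2 .
\end{equation}
We have $c\neq0$. Otherwise $N$ is triangular, so $a_2=d_2=0$, and $\delta=ad$ has degree at most $2$.

Let $G$ be the group of matrices $g=\smat{\lambda}{\alpha+\beta z}{0}{\mu}$ with $\lambda,\mu\in\C^*$ and $\alpha,\beta\in\C$. These are exactly the entire matrices for which $\Delta g\Delta^{-1}$ is holomorphic and invertible at $\infty$. The group $G$ acts on $\cA(\gamma)$ by $B\mapsto gB(g^\sigma)^{-1}$. We define $\mathbf S(\gamma)=\cA(\gamma)/G$.

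\begin{Lemma}\label{series}
Let $0<|p|<1$. Let $K(w)$ be a polynomial $2\times2$ matrix such that $K(0)$ has the eigenvalue $1$ and an eigenvalue of modulus less than $1$. The solutions of $y(w)=K(w)y(pw)$ that are holomorphic at $0$ form a space of dimension one. A nonzero solution is entire and has $y(0)\neq0$. If $K$ has bounded degree and depends holomorphically on parameters, then locally a nonzero solution can be chosen holomorphic in the parameters.
\end{Lemma}

\begin{proof}
Write $K=\sum_{k=0}^mK_kw^k$ and $y=\sum_{n\geq0} y_nw^n$. The equation says that $K_0y_0=y_0$ and
\[
(1-p^nK_0)y_n=\sum_{k=1}^{m}p^{n-k}K_ky_{n-k}\qquad(n\geq1),
\]
where $y_j=0$ for $j<0$. For $n\geq1$ the matrix $1-p^nK_0$ is invertible, and it tends to $1$. Hence $y_0$ determines $y$, and $|y_n|\leq C|p|^n\max_{1\le k\le m}|y_{n-k}|$. It follows that $R^n|y_n|$ is bounded for every $R\ge1$. These estimates are locally uniform in the parameters. Since the eigenvalue $1$ is simple, $y_0$ can locally be chosen holomorphic in them.
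\end{proof}

\begin{Lemma}\label{local}
Let $B\in\cA(\gamma)$.
\begin{enumerate}
\item[$(1)$] There is an entire solution $Y\neq0$ of $Y=BY^\sigma$, unique up to a scalar. One has $Y(0)\neq0$, and $Y$ has no zeros outside $\{\gamma q^{-n}\mid n\geq0\}$.
\item[$(2)$] There is a holomorphic matrix $P$ on $\C^*$, unique up to a scalar, such that
\[
PB=JP^\sigma
\]
and $\widehat P:=\Delta P\Delta^{-1}$ is holomorphic and invertible at $\infty$. Its determinant is a nonzero constant times $D$.
\end{enumerate}
Locally, $Y$ and $P$ can be chosen to depend holomorphically on $B$.
\end{Lemma}

\begin{proof}
(1) Apply Lemma~\ref{series}. For the last assertion, use $Y(z)=B(z)\cdots B(q^{n-1}z)Y(q^nz)$ with $n$ large, and note that $B$ is invertible outside $\{0,\gamma\}$.

(2) The equation for $P$ is equivalent to $\widehat P\widetilde B=\widetilde J\widehat P^\sigma$, where $\widetilde J=\Delta J(\Delta^\sigma)^{-1}=\smat{0}{z^2/q}{z}{0}$. In terms of the rows $r_1,r_2$ of $\widehat P$, this is equivalent to
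\begin{equation}\label{rows}
r_2(qz)=qz^{-2}r_1(z)\widetilde B(z),\qquad r_1(q^2z)=r_1(z)K(z),\qquad K(z):=z^{-3}\widetilde B(z)\widetilde B(qz).
\end{equation}
Write $\widetilde B=Nz^2+N_1z+\cdots$. Since $N^2=0$, the matrix $K$ is a polynomial in $1/z$, with $K(\infty)=qNN_1+q^2N_1N$. We have $N\neq0$, because $\det\widetilde B$ has degree $3$. Choose a basis in which $N=\smat0100$. The coefficient of $z^3$ in $\det \widetilde B=\delta/q$ shows that the lower left entry of $N_1$ is $1/q$. So in this basis
\[
K(\infty)=\mat{1}{*}{0}{q}.
\]
Apply Lemma~\ref{series}, with $p=q^2$, to the transpose of $r_1(1/w)$. It gives a solution $r_1$, unique up to a scalar, which is entire in $1/z$ and satisfies $r_1(\infty)K(\infty)=r_1(\infty)\neq0$.

The first equation in \eqref{rows} now defines $r_2$, and $r_2(\infty)=q\,r_1(\infty)N$. The rows killed by $N$ are eigenvectors of $K(\infty)$ for the eigenvalue $q$. Hence $r_1(\infty)N\neq0$. As $N$ is nilpotent, $r_1(\infty)$ and $r_2(\infty)$ are independent.

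Finally, $\delta\det P=-z^3\det P^\sigma$. So $\det P/D$ is $\sigma$-invariant, and it is holomorphic and nonzero at $\infty$. It is therefore a nonzero constant.
\end{proof}

\section{Definition of the monodromy space $\cR(\gamma)$}\label{R}

Let $\Theta$ be the space of holomorphic maps $s\colon\C^*\to\C^2$ with $s=Js^\sigma$. These are the vectors $s=(f,f^\sigma)^{\rm t}$ with
\[
f(z)=z^3f(q^2z).
\]
Such functions $f$ are the sections of a line bundle of degree $3$ on $\C^*/q^{2\Z}$. So $\dim\Theta=3$, and each $f\ne0$ has exactly three zeros modulo $q^{2\Z}$, counted with multiplicity. The zero set of $s$ is invariant under $q^\Z$.

We define $\cR(0)$ as the set of $[s]\in\PP(\Theta)$ such that $s$ has no zeros. For $\gamma\neq0$, we define $\cR(\gamma)$ as the set of pairs $([s],\ell)$, with $[s]\in\PP(\Theta)$ and $\ell\subset\C^2$ a line, such that
\begin{enumerate}
\item[(i)] $s(z_0)\in\ell$;
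\item[(ii)] $s$ has no zeros outside $\gamma q^\Z$;
\item[(iii)] if $s(z_0)=0$, then $s'(z_0)\notin\ell$.
\end{enumerate}
When $\gamma=0$, everything said below about $\ell$ and the points $z_n$ is to be omitted.

\begin{Proposition}\label{cubic}\leavevmode
\begin{enumerate}
\item[$(1)$] The set $C_q$ of $[s]\in\PP(\Theta)$ such that $s$ has a zero is a smooth cubic, isomorphic to $\C^*/q^\Z$. Thus $\cR(0)=\PP(\Theta)\setminus C_q$.
\item[$(2)$] For $\gamma\ne0$, the space $\cR(\gamma)$ is the complement of the strict transform of $C_q$ in the blow-up of $\PP(\Theta)$ at a point of $C_q$.
\item[$(3)$] Up to projective equivalence, every smooth plane cubic occurs in $(1)$, and every smooth plane cubic with a marked point occurs in $(2)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(1) The condition $s(\zeta)=0$ says that $f$ vanishes at $\zeta$ and $q\zeta$, which are distinct modulo $q^{2\Z}$. By Riemann--Roch, the evaluation $\Theta\to\C^2$ at $\zeta$ is surjective, with kernel a line $\C s_\zeta$. This defines a holomorphic map $\varphi\colon\C^*/q^\Z\to\PP(\Theta)$, $\zeta\mapsto[s_\zeta]$, with image $C_q$.

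As $f$ cannot have four zeros, $\varphi$ is injective and $s_\zeta'(\zeta)\neq0$. Choose $s_\zeta$ locally holomorphic in $\zeta$. Differentiating $s_\zeta(\zeta)=0$ gives $(\partial_\zeta s_\zeta)(\zeta)=-s_\zeta'(\zeta)\neq0$. So $\partial_\zeta s_\zeta\notin\C s_\zeta$, and $\varphi$ is an embedding. A smooth plane curve of genus one is a cubic.

(2) The pairs satisfying (i) form the blow-up of $\PP(\Theta)$ at $\varphi(z_0)$. As $\zeta\to z_0$, the line spanned by $s_\zeta(z_0)$ tends to the line spanned by $s_{z_0}'(z_0)$. So the strict transform of $C_q$ consists of the pairs violating (ii) or (iii).

(3) Every curve of genus one is isomorphic to some $\C^*/q^\Z$, and isomorphic smooth cubics are projectively equivalent. As $\gamma$ runs through $\C^*$, the point $\varphi(z_0)$ runs through $C_q$.
\end{proof}

\emph{The Riemann--Hilbert map.} Let $B\in\cA(\gamma)$, and take $Y$ and $P$ from Lemma~\ref{local}. Put
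\[
s=PY,\qquad \ell=\im P(z_0).
\]
Then $s=PBY^\sigma=Js^\sigma$, so $s\in\Theta$. Since $\det P$ has a simple zero at $z_0$, the space $\ell$ is a line. Condition (i) is clear, and (ii) follows from Lemma~\ref{local}.

For (iii), note that $Y(z_0)\neq0$, and choose $v\in\C^2$ independent of $Y(z_0)$. The function $\det(s,Pv)$ has a simple zero at $z_0$. If $s(z_0)=0$, this says that $\det(s'(z_0),P(z_0)v)\neq0$. Hence $P(z_0)v$ spans $\ell$ and $s'(z_0)\notin\ell$.

Replacing $B$ by $gB(g^\sigma)^{-1}$ with $g\in G$ replaces $Y$ by $gY$ and $P$ by $Pg^{-1}$. Thus we obtain a map
\[
\RH\colon\ \mathbf S(\gamma)\to\cR(\gamma),\qquad B\mapsto([s],\ell).
\]

\begin{Proposition}\label{bij}
The map $\RH\colon\mathbf S(\gamma)\to\cR(\gamma)$ is a bijection.
\end{Proposition}

\begin{proof}
\emph{Injectivity.} Let $B_1,B_2$ have the same image, with solutions $Y_j,P_j$. Rescale so that $P_1Y_1=P_2Y_2$, and put $g=P_2^{-1}P_1$. Then
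\[
gB_1=B_2g^\sigma,\qquad gY_1=Y_2,\qquad \det g=k\in\C^*,
\]
and $\Delta g\Delta^{-1}$ is holomorphic and invertible at $\infty$. It suffices to show that $g$ is entire, for then $g\in G$.

In $\C^*$, the matrix $g$ can have poles only at the points $z_n$. The adjugate of $P_2(z_0)$ kills $\im P_2(z_0)=\im P_1(z_0)$, and $\det P_2$ has a simple zero at $z_0$. So $g$ is holomorphic at $z_0$. The relation $g^\sigma=B_2^{-1}gB_1$ then shows that it is holomorphic at every $z_n$.

Near $0$, choose holomorphic matrices $T_j$ with determinant $1$ and first column $Y_j$. Then
\[
T_j^{-1}B_jT_j^\sigma=\mat{1}{\eta_j}{0}{\delta},\qquad T_2^{-1}gT_1=\mat{1}{h}{0}{k},
\]
where $\eta_j$ is holomorphic at $0$ and $h$ is holomorphic on a punctured disc. The relation $gB_1=B_2g^\sigma$ becomes
\[
h^\sigma=\delta h+\eta_1-k\eta_2 .
\]
Choose $\rho>0$ so small that $|\delta|\leq1/2$ and $|\eta_1-k\eta_2|\le C$ for $|z|\leq\rho$. The maximum $m_n$ of $|h|$ on $|q|^{n+1}\rho\leq|z|\leq|q|^n\rho$ satisfies $m_{n+1}\leq m_n/2+C$. So $h$ is bounded, and $g$ is holomorphic at $0$.

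\emph{Surjectivity.} Let $([s],\ell)\in\cR(\gamma)$. We construct a vector bundle on $\PP^1$ and determine its splitting type.

\emph{Step 1. The bundle on $\C^*$.} Define lines $\ell_n$ by $\ell_0=\ell$ and $\ell_n=J(z_n)\ell_{n+1}$. Let $\cV\subset O_{\C^*}^2$ be the sheaf of vectors $v$ with $v(z_n)\in\ell_n$ for all $n\geq0$. It is locally free of rank two, and the determinant identifies $\Lambda^2\cV$ with $D\cdot O_{\C^*}$. The operation $v\mapsto Jv^\sigma$ maps $\cV$ into itself. By (i), $s$ is a section of $\cV$.

Let $\Omega$ be a small punctured disc around $0$. We claim that $s$ has no zeros on $\Omega$ as a section of the bundle $\cV$. By (ii), only the points $z_n$ need attention. A zero at $z_n$ means that $s(z_n)=0$ and $s'(z_n)\in\ell_n$. In that case $s(z_j)=0$ and $s'(z_j)=qJ(z_j)s'(z_{j+1})$ for all $j$. Hence $s'(z_0)\in\ell$, contrary to (iii).

\emph{Step 2. A frame at $0$.} Since $H^1(\Omega,O)=0$, we can complete $s$ to a frame $S=(s,s_2)$ of $\cV$ over $\Omega$ with $\det S=D$. The matrix $U=S^{-1}JS^\sigma$ is holomorphic on $\Omega$ and has the form
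\[
U=\mat{1}{\eta}{0}{\delta}.
\]
Replacing $s_2$ by $s_2+hs$ replaces $\eta$ by $\eta+h^\sigma-\delta h$. Let $\sum_{n\geq1}\eta_{-n}z^{-n}$ be the principal part of $\eta$. It is entire in $1/z$. A function $h=\sum_{n\geq1}h_nz^{-n}$ removes it if
\begin{equation}\label{fix}
h_n=q^n(\gamma h_{n+2}-h_{n+3}-\eta_{-n})\qquad(n\geq1).
\end{equation}
Choose $n_0$ with $|q|^{n_0}(1+|\gamma|)<1$. For every $R\geq1$, the right hand side of \eqref{fix} is a contraction on the Banach space of sequences $(h_n)_{n\geq n_0}$ with norm $\sup R^n|h_n|$. The fixed point is independent of $R$, by uniqueness for $R=1$. Define the remaining $h_n$ by \eqref{fix}, in descending order. Then $h$ is entire in $1/z$. So we may assume that $U$ is holomorphic at $0$.

\emph{Step 3. The bundle on $\PP^1$.} Extend $\cV$ to a bundle $\cW$ on $\PP^1$ by declaring $S$ to be a frame at $0$ and $\Delta^{-1}$ to be a frame at $\infty$. By the Birkhoff--Grothendieck theorem, there are a frame $P$ of $\cW$ over $\C$ and a matrix $\Lambda=\diag(z^{k_1},z^{k_2})$, with integers $k_1\leq k_2$, such that $P\Lambda^{-1}$ is a frame at $\infty$. Thus $P$ is a holomorphic matrix on $\C^*$, and
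\[
T=P^{-1}S\quad\text{and}\quad Q=\Delta P\Lambda^{-1}
\]
are holomorphic and invertible at $0$ and at $\infty$, respectively.

The function $\det P/D$ is entire and has no zeros. At $\infty$ it is $z^{k_1+k_2-1}$ times a unit. Hence it is constant, and $k_1+k_2=1$.

\emph{Step 4. The equation.} Put $B=P^{-1}JP^\sigma$. It is holomorphic on $\C^*$ by Step~1, and near $0$ it equals $TU(T^\sigma)^{-1}$. So $B$ is entire, $B(0)$ has trace $1$, and $\det B=-z^3D^\sigma/D=\delta$. At $\infty$, the matrix
\[
\Lambda B(\Lambda^\sigma)^{-1}=Q^{-1}\widetilde JQ^\sigma
\]
is $O(z^2)$, with nilpotent coefficient of $z^2$. Therefore $B$ is polynomial, and its lower left entry has degree at most $2-(k_2-k_1)$.

If that entry were zero, nilpotency would force both diagonal entries to have degree at most $1$. This contradicts $\deg\delta=3$. So $k_2-k_1\leq2$. Since $k_2-k_1$ is odd, $(k_1,k_2)=(0,1)$, that is, $\Lambda=\Delta$. Hence $B\in\cA(\gamma)$, and $P$ is the matrix of Lemma~\ref{local}(2).

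The vector $P^{-1}s$ solves $Y=BY^\sigma$. Near $0$ it is the first column of $T$, so by Lemma~\ref{series} it is the entire solution. Finally, $\im P(z_0)=\ell$, because $P$ is a frame of $\cV$. Thus $\RH(B)=([s],\ell)$.
\end{proof}

\section{Construction of $\cM(\gamma)$}\label{M}

As in \cite[Section~4]{PT}, we use the entry $c=c_0+c_1z\neq0$ to choose normal forms. An element of $G$ multiplies $c$ by $\mu/\lambda$, and scalar matrices act trivially. The element with $\lambda=\mu=1$ replaces $a$ by $a+(\alpha+\beta z)c$. Consequently:
\begin{itemize}
\item an orbit with $c_0\neq0$ contains exactly one matrix with $c_0=1$ and $a_0=a_1=0$;
\item an orbit with $c_1\neq0$ contains exactly one matrix with $c_1=1$ and $a_1=a_2=0$.
\end{itemize}
Let $\cM_1$ and $\cM_2$ be the affine varieties of these normal forms. On the orbits with $c_0c_1\neq0$, the passage from either normal form to the other is a morphism. Gluing gives a variety $\cM(\gamma)$ whose set of points is $\mathbf S(\gamma)$. It is separated, because $[c_0:c_1]$ defines an affine morphism to $\PP^1$.

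\begin{Proposition}\label{charts}
The variety $\cM(\gamma)$ is covered by Zariski open subsets isomorphic to $Z$, three if $\gamma=0$ and four if $\gamma\neq0$. In particular it is a smooth surface.
\end{Proposition}

\begin{proof}
\emph{The chart $\cM_1$.} By \eqref{deg} and the trace condition, we can write
\[
c=1+uz,\qquad a=tz^2,\qquad d=1+(e+u)z-qtz^2 .
\]
The condition $\det B=\delta$ reads $bc=z^2(td+z-\gamma)$. Comparing coefficients gives $b=z^2(t-\gamma+wz)$, with
\begin{equation}\label{M1}
w=1+te+\gamma u,\qquad uw=-qt^2 .
\end{equation}
So $\cM_1$ is the subvariety \eqref{M1} of $\C^4$.

On $U_1=\{w\neq0\}$, put $x=t$ and $y=e-\gamma qt/w$. Then \eqref{M1} is equivalent to $w=1+xy$ and $u=-qx^2/w$. Hence $U_1\cong Z$. If $w=0$, then $t=0$ and $\gamma u=-1$. So $\cM_1=U_1$ for $\gamma=0$.

For $\gamma\neq0$, the rest of $\cM_1$ lies in $U_2=\{u\neq0\}$. There we put $x=t$ and $y=e+qt/u$. Then \eqref{M1} is equivalent to $-\gamma u=1+xy$ and $w=-qx^2/u$. Hence $U_2\cong Z$.

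\emph{The chart $\cM_2$.} Here
\[
c=v+z,\qquad a=\tau,\qquad d=1-\tau+d_1z .
\]
The entry $b$ exists, and is unique, exactly when $ad-\delta$ vanishes at $z=-v$. With $\omega=d(-v)$, the equations of $\cM_2$ are
\begin{equation}\label{M2}
\tau+\omega+d_1v=1,\qquad \tau\omega=v^2(v+\gamma).
\end{equation}
On $U_3=\{\tau\neq0\}$, put $x=v$ and $y=-d_1-v(v+\gamma)/\tau$. Then \eqref{M2} is equivalent to $\tau=1+xy$ and $\omega=x^2(x+\gamma)/\tau$. Hence $U_3\cong Z$. By symmetry, $U_4=\{\omega\neq0\}\cong Z$. A point with $\tau=\omega=0$ has $v\neq0$, so it lies in $\cM_1$.
\end{proof}

\begin{Theorem}\label{iso}
For all $0<|q|<1$ and $\gamma\in\C$, the map $\RH\colon\cM(\gamma)\to\cR(\gamma)$ is biholomorphic.
\end{Theorem}

\begin{proof}
On $\cM_1$ and on $\cM_2$ the matrix $B$ is a holomorphic function of the point. By Lemma~\ref{local}, $s$ and $P(z_0)$ can locally be chosen holomorphic too, and $P(z_0)$ has constant rank one. So $\RH$ is holomorphic. It is bijective by Proposition~\ref{bij}. Both spaces are smooth surfaces, by Propositions~\ref{cubic} and~\ref{charts}. A holomorphic bijection between complex manifolds of the same dimension is biholomorphic.
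\end{proof}

\begin{Corollary}\label{torus}
Let $C\subset\PP^2$ be a smooth cubic. Then $\PP^2\setminus C$ contains three disjoint closed analytic curves, each biholomorphic to $\C$, whose complement is biholomorphic to $\C^*\times\C^*$.
\end{Corollary}

\begin{proof}
By Proposition~\ref{cubic} and Theorem~\ref{iso}, we may work in $\cM(0)$. By \eqref{M1}, the open set $c_0c_1\neq0$ is the torus with coordinates $t,u$. Its complement consists of the line $t=u=0$ in $\cM_1$ and the two lines $v=0$, $\tau\in\{0,1\}$ in $\cM_2$.
\end{proof}

\begin{Remark}\label{nonalg}
The varieties $\cM(0)$ and $\PP^2\setminus C$ are not algebraically isomorphic. Otherwise the torus would be the complement of four irreducible curves in $\PP^2$. Its group of units modulo constants would then have rank three instead of two.

Likewise, no Zariski open subset of $\PP^2\setminus C$ is isomorphic to $Z$. Indeed, $Z$ contains a torus, and the boundary of any smooth completion of a torus consists of rational curves.
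\end{Remark}

\section{The Oka property}\label{O}

We use the following published results.
\begin{enumerate}
\item[(a)] If finitely many complete holomorphic vector fields span the tangent space of $X$ at every point, then $X$ is Oka (\cite{Gr}, \cite[Section~5.6]{F}).
\item[(b)] If every point of $X$ has a Zariski open neighbourhood which is Oka, then $X$ is Oka \cite[Theorem~1.4]{Ku}.
\item[(c)] If $X'\to X$ is an unramified holomorphic covering, then $X$ is Oka if and only if $X'$ is Oka \cite[Section~5.6]{F}.
\end{enumerate}

\begin{Theorem}\label{oka}
The following surfaces are Oka manifolds.
\begin{enumerate}
\item[$(1)$] The complement of a smooth cubic curve $C\subset\PP^2$.
\item[$(2)$] The complement of the strict transform of $C$ in the blow-up of $\PP^2$ at finitely many distinct points of $C$.
\item[$(3)$] The complement of a smooth anticanonical curve $E$ in a del Pezzo surface $X$.
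\end{enumerate}
\end{Theorem}

\begin{proof}
Consider on $Z$ the vector fields $(1+xy)\partial_x$ and $(1+xy)\partial_y$. They span every tangent space. The flow of the first at time $t$ is
\[
(x,y)\mapsto\Big(x+(1+xy)\frac{e^{ty}-1}{y},\ y\Big).
\]
This is entire, and it multiplies $1+xy$ by $e^{ty}$. So the first field is complete on $Z$, and by symmetry so is the second. By (a), $Z$ is Oka. By (b) and Proposition~\ref{charts}, $\cM(\gamma)$ is Oka. By Theorem~\ref{iso}, so is $\cR(\gamma)$.

In view of Proposition~\ref{cubic}, this proves (1), and also (2) for one point. For several points, delete all exceptional curves but one. What remains is a Zariski open subset isomorphic to the surface for one point. These subsets cover the surface, so (b) gives (2).

For (3), suppose first that $X\not\cong\PP^1\times\PP^1$. Then $X$ is the blow-up of $\PP^2$ at $r\geq0$ distinct points. The curve $E$ has intersection number $1$ with each exceptional curve. So it is the strict transform of a smooth cubic through these points, and (1) or (2) applies.

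If $X=\PP^1\times\PP^1$, let $\pi\colon X'\to X$ be the double cover branched along $E$, with ramification curve $E'$. Then $-K_{X'}=\pi^*O(1,1)=O(E')$. So $X'$ is a del Pezzo surface of degree four, and $E'$ is a smooth anticanonical curve. By the previous case $X'\setminus E'$ is Oka. It is an unramified cover of $X\setminus E$, so (c) applies.
\end{proof}

The surfaces in (1) and (3) are affine. A Stein Oka manifold is elliptic in Gromov's sense \cite[3.2.A]{Gr}, so they also carry dominating holomorphic sprays. Together with the facts recalled in the introduction, we obtain the following.

\begin{Corollary}
The complement of a smooth curve in $\PP^2$ is Oka if and only if the curve has degree at most three. Moreover, every affine cubic surface in $\C^3$ with smooth projective closure and smooth curve at infinity is Oka. An example is $x^3+y^3+z^3=1$.
\end{Corollary}

For cubics of higher dimension an elementary argument is available, because they contain lines. It does not apply to curves. We include it in order to complete the case of degree three.

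\begin{Corollary}
For every $n\geq2$, the complement of a smooth cubic hypersurface in $\PP^n$ is Oka.
\end{Corollary}

\begin{proof}
The case $n=2$ is Theorem~\ref{oka}. Let $n\geq3$ and let $X=\{f=0\}$ be the hypersurface. By (c), it suffices to treat the triple cover $V=\{f=1\}\subset\C^{n+1}$ of $\PP^n\setminus X$.

For a line $L\subset X$ spanned by vectors $p_1,p_2$, put $\xi_L=df(p_2)\,p_1-df(p_1)\,p_2$. This field is tangent to $V$ and to the planes $y+\C p_1+\C p_2$. On each of these planes $f$ has degree at most two. So $\xi_L$ is affine linear on each plane, hence complete. For $y\in V$ put $H=\PP(T_yV)$. If $L\not\subset H$, then $\xi_L(y)$ represents the point $L\cap H$.

Let $n=3$. At least $24$ of the $27$ lines of $X$ are not contained in $H$. A line on $X$ meets ten of the other lines. A line not on $X$ meets at most nine of them, since at most three pass through any point. So the points $L\cap H$ are not collinear, and the vectors $\xi_L(y)$ span $T_yV$.

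For $n>3$, a general four-dimensional subspace $\Pi\ni y$ cuts out a smooth cubic surface, by Bertini's theorem. The span of the $\xi_L(y)$ thus contains $\Pi\cap T_yV$ for general $\Pi$, and so it equals $T_yV$.

As the fields are algebraic, finitely many of them span every tangent space. Now apply (a).
\end{proof}

\end{document}
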